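\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\T}{\mathbb{T}^3}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\fr}{\mathrm{free}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\spec}{sp}

\begin{document}

\title{\bf Observability without Geometric Control for Wave Equations with a White Noise Potential}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We prove that the wave equation on the three-dimensional torus with a spatial white noise potential is almost surely observable from any given set of positive measure. No geometric control condition is needed, and the observation time depends only on the strength of the noise and the measure of the set. The proof rests on an identity in which the It\^o correction of the noise acts as a damping on the whole torus. Low frequencies are handled by a Carleman estimate with a singular weight. Controllability of the corresponding wave, Schr\"odinger and heat equations follows.
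\end{abstract}

\noindent{\bf 2020 Mathematics Subject Classification.} Primary 93B07; Secondary 35L05, 35R60, 46L54.

\medskip

\noindent{\bf Key Words.} Observability estimate, Anderson Hamiltonian, geometric control condition, intrinsic freeness, Carleman estimate.

\section{Introduction and main results}

Let $\T=(\mathbb{R}/2\pi\mathbb{Z})^3$, and let $\omega\subset\T$ be a deterministic measurable set with $|\omega|>0$. We write $(\cdot,\cdot)$ and $\|\cdot\|$ for the scalar product and the norm of the complex space $L^2(\T)$, and $\|\cdot\|_\omega$ for the norm of $L^2(\omega)$. Fix $\sigma>0$ and let $\xi$ be a real Gaussian white noise on $\T$ of strength $\sigma$, so that $\E|\langle\xi,f\rangle|^2=\sigma^2\|f\|^2$.

The Anderson Hamiltonian $H$ is the limit, in probability and in the norm resolvent sense, of $-\Delta+\xi^\varepsilon+c^\varepsilon$. Here $\xi^\varepsilon$ is a mollification of $\xi$ and the $c^\varepsilon$ are suitable diverging constants. To describe $H$, let $X$ and $Y$ be the solutions with mean zero of
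\begin{equation}\label{XY}
\Delta X=\xi-\langle\xi\rangle,\qquad -\Delta Y=N-\langle N\rangle,
\end{equation}
where $\langle\cdot\rangle$ is the average over $\T$ and $N=\lim(|\nabla X^\varepsilon|^2-\E|\nabla X^\varepsilon|^2)$ is the Wick square of $\nabla X$. Put
\[
W=X+Y,\qquad \rho=e^{2W},\qquad \cH^1=e^WH^1(\T),
\]
and let $\cH^{-1}$ be the dual of $\cH^1$ with pivot space $L^2(\T)$. We shall use the following known description of $H$, which is based on the exponential transform of \cite{HL}. See \cite{GUZ,MvZ,MO}, and \cite{La} for another construction.

\begin{proposition}\label{p1}
Almost surely, $X\in C^{1/2-\varepsilon}$, $N\in C^{-1-\varepsilon}$ and $Y\in C^{1-\varepsilon}$ for every $\varepsilon>0$. Moreover, $H$ is the self-adjoint operator associated with the closed form
\begin{equation}\label{form}
\mathfrak a(e^Wv,e^W\varphi)=\int_{\T}\big[\rho\nabla v\cdot\nabla\bar\varphi+V_1\cdot\nabla(v\bar\varphi)+V_0v\bar\varphi\big]dx,\qquad v,\varphi\in H^1(\T),
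\end{equation}
for certain random coefficients
\begin{equation}\label{V}
V_0\in L^\infty(\T;\mathbb{R}),\qquad V_1\in C(\T;\mathbb{R}^3).
\end{equation}
\end{proposition}

In these references the lower order part of the form is a distribution of class $C^{-s}$ with $s<1$, and any such distribution can be written as $V_0-\dv V_1$. Their choices of $W$ differ by $C^1$ functions, which affects only $V_0$ and $V_1$. We use nothing about these two coefficients beyond (\ref{V}). So from now on $H$ is the operator defined by (\ref{form}) for \emph{any} $V_0,V_1$ satisfying (\ref{V}), and the exceptional null sets below do not depend on them. The operator $H$ is bounded below and has compact resolvent.

We are concerned with the wave equation
\begin{equation}\label{wave}
\left\{\begin{array}{ll}
y_{tt}+Hy=0&\text{in }(0,T)\times\T,\\[2pt]
y(0)=y_0,\quad y_t(0)=y_1&\text{in }\T,
\end{array}\right.
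\end{equation}
which is well posed in $L^2(\T)\times\cH^{-1}$ by the spectral theorem. Our main result is the following observability estimate.

\begin{theorem}\label{t1}
There is a constant $C_\sigma$, depending only on $\sigma$, with the following property. Let $|\omega|>0$ and $T\ge C_\sigma|\omega|^{-2}$. Then, almost surely, there is a finite constant $C$ such that the solutions of (\ref{wave}) satisfy
\begin{equation}\label{obs}
\|(y_0,y_1)\|^2_{L^2(\T)\times\cH^{-1}}\le C\int_0^T\!\!\int_\omega|y|^2dxdt,\qquad\forall\,(y_0,y_1)\in L^2(\T)\times\cH^{-1}.
\end{equation}
\end{theorem}

The estimate is pathwise, so the data may depend on the noise in an arbitrary way.

\begin{corollary}\label{c1}
Let $|\omega|>0$. Almost surely the following assertions hold, with controls $g\in L^2((0,T)\times\T)$.
\begin{enumerate}
\item[(i)] The equation $y_{tt}+Hy=1_\omega g$ is exactly controllable in $\cH^1\times L^2(\T)$ in any time $T\ge C_\sigma|\omega|^{-2}$.
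\item[(ii)] In any time $T>0$, the equation $iy_t-Hy=1_\omega g$ is exactly controllable in $L^2(\T)$, and the parabolic Anderson model $y_t+Hy=1_\omega g$ is null controllable in $L^2(\T)$.
\item[(iii)] There is $c>0$ such that $\|u\|_\omega\ge c\|u\|$ for all eigenfunctions $u$ of $H$.
\end{enumerate}
\end{corollary}

For smooth coefficients, observability of waves is essentially equivalent to the geometric control condition, which asks that every ray meet $\omega$ (\cite{BLR,BG1}). The same condition governs the extensions to $C^1$ metrics \cite{BDL}, to rough sets on tori \cite{BG2} and to random observation sets \cite{HPT}. For coefficients that are only H\"older continuous, it is known that observability can be lost \cite{CZ}. Theorem \ref{t1} shows that roughness can also create it.

Much less is known for the Anderson Hamiltonian. The closest work is that of Moench \cite{Mo}, who proves unique continuation for eigenfunctions in dimensions one and two, and null controllability of the heat equation from open sets in dimension one. He points out that dimension three calls for another method. We know of no earlier observability or controllability result for $H$ in dimension greater than one. For noise that is white in time, a different gain, namely unique continuation across characteristic surfaces, was found in \cite{LL}.

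\begin{remark}
Theorem \ref{t1} fails for $-\Delta+q$ with any $q\in L^\infty(\T)$, and hence for every mollification of the noise. Indeed, let $\omega$ be a small ball and choose a smooth $\psi(x_2,x_3)\not\equiv0$ that vanishes on $\omega$. For $k\in\mathbb{N}$, the function $e^{ik(x_1-t)}\psi$ solves the wave equation up to a source that is bounded in $L^2$. It therefore differs from the exact solution with the same data by $O(1/k)$ in $L^2((0,T)\times\T)$, which contradicts (\ref{obs}).
\end{remark}

\begin{remark}
Apply Theorem \ref{t1} to a countable base of balls. It follows that, almost surely, (\ref{wave}) is observable from \emph{every} nonempty open set in some finite time. The choice $V_0=0$, $V_1=0$ gives a positive H\"older function $\rho$ for which $\rho v_{tt}=\dv(\rho\nabla v)$, an equation with propagation speed one, has this property.
\end{remark}

Our method has some resemblance to that of Zhang \cite{Z} for potentials that are white in time. He derives an exact identity in which the noise appears through its It\^o correction, and then chooses a weight, with a singular factor, that makes the identity coercive. A spatial noise comes with no filtration to which the solutions are adapted, so the identity of \cite{Z} does not apply as it stands. We obtain a different identity after replacing the Gaussian coefficients of $\xi$ by free semicircular variables, for which an It\^o rule is available. The role of the weight is played by a damped resolvent. At frequency $k$, the real part of the It\^o correction cancels the renormalization constant, and its imaginary part is $k\sigma^2/4\pi$ to leading order. This is the size of a damping of order one, and it is present at every point of $\T$. The outcome is the following estimate.

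\begin{theorem}\label{t2}
Let $|\omega|>0$. There is a constant $C_0=C'_\sigma|\omega|^{-2}\ge1$, with $C_\sigma'$ depending only on $\sigma$, and almost surely there is $k_0\ge1$, such that
\begin{equation}\label{hautus}
\|u\|\le C_0\Big(\frac1k\|(H-k^2)u\|+\|u\|_\omega\Big),\qquad\forall\,u\in D(H),\quad\forall\,k\ge k_0.
\end{equation}
\end{theorem}

The physical picture, which is not used in the proofs, is that of the kinetic limit \cite{Sp,EY}: in dimension three, white noise scatters waves at a rate that does not depend on their frequency. Several of our tools are borrowed. The passage from free to Gaussian variables is the intrinsic freeness theorem of Bandeira, Boedihardjo and van Handel \cite{BBH}. Our weight is an approximate solution of the Dyson equation, or self-consistent Born approximation, and the use of the Ward identity to prove its stability is familiar in random matrix theory (see \cite{AEK}). For other uses of random operator bounds in the study of Schr\"odinger operators, see \cite{BDH,CMS}. We treat only the flat torus.

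The paper is arranged as follows. Section \ref{s2} contains the basic identity. In Section \ref{s3} we deduce a resolvent estimate for the free model, and in Section \ref{s4} we transfer it to the Gaussian model. Section \ref{s5} supplies the unique continuation property needed at low frequencies. Theorems \ref{t1}--\ref{t2} and Corollary \ref{c1} are proved in Section \ref{s6}.

\section{Identity for an operator driven by free noise}\label{s2}

Let $\mathcal F=\bigoplus_{m\ge0}(\mathbb{C}^n)^{\otimes m}$ be the full Fock space, and let $l_j$ be tensor multiplication on the left by the $j$-th basis vector of $\mathbb{C}^n$. The operators $s_j=l_j+l_j^*$ form a free semicircular family, and
\begin{equation}\label{ito}
l_i^*l_j=\delta_{ij}.
\end{equation}
This relation takes the place of the rule $(dw)^2=dt$. Given bounded self-adjoint operators $B_1,\dots,B_n$ on a Hilbert space $\mathfrak h$, put
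\[
L=\sum_jB_j\otimes l_j,\qquad \eta(M)=\sum_jB_jMB_j .
\]
An operator $M$ on $\mathfrak h$ is identified with $M\otimes1$ on $\mathfrak h\otimes\mathcal F$.

\begin{theorem}\label{tid}
Let $A$ be a closed operator on $\mathfrak h$ with bounded inverse $M$. Then, on the domain of $A\otimes 1$,
\begin{equation}\label{id}
(1+L^*M)\,A\,(1+ML)=A+L+L^*+\eta(M).
\end{equation}
If $\|\eta(M^*M)\|\le1-\delta$ and $\|\eta(MM^*)\|\le1-\delta$ for some $\delta\in(0,1)$, then this operator has an inverse of norm at most $4\delta^{-2}\|M\|$.
\end{theorem}

\begin{proof}
By (\ref{ito}), $L^*RL=\eta(R)$ for every bounded operator $R$ on $\mathfrak h$. Expanding the product gives (\ref{id}). The same rule gives $\|ML\|^2=\|\eta(M^*M)\|$ and $\|L^*M\|^2=\|\eta(MM^*)\|$. Hence $\|ML\|$ and $\|L^*M\|$ are at most $1-\delta/2$, and the two outer factors have inverses of norm at most $2/\delta$. Finally, $1+ML$ maps the domain of $A$ onto itself, because this domain contains the range of $ML$.
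\end{proof}

\begin{remark}
Fock space computations of this type are classical in free probability; see \cite{Ha,Le}. The term $\eta(M)$ is the counterpart of the term $\theta^2\ell_t(du_t)^2$ in \cite[Theorem 2.1]{Z}.
\end{remark}

\section{Resolvent estimate for the free model}\label{s3}

In this section and the next, $k$ is large, and the constants $C,c>0$ and the symbols $O(\cdot)$, $o(\cdot)$ are deterministic. They may depend on $\sigma$ and $\omega$. Set
\[
K=k^{21/20},\qquad \gamma=\frac{\sigma^2}{4\pi},\qquad \chi=\frac\gamma2\,1_\omega .
\]
Fix a smooth radial function $\phi:\mathbb{R}^3\to[0,1]$ with $\phi(p)=1$ for $|p|\le1$ and $\phi(p)=0$ for $|p|\ge2$. Let $\Pi_R$ be the Fourier multiplier $\phi(p/R)$. If $(e_j)$ is the real trigonometric orthonormal basis, then
\[
\xi_K:=\Pi_K\xi=\sum_jg_jB_j,\qquad B_j=\sigma\Pi_Ke_j ,
\]
where the sum is finite and the $g_j$ are independent standard Gaussian variables. We define $L$ and $\eta$ by means of the multiplication operators $B_j$. With $c_K=\E|\nabla\Pi_KX|^2$, put
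\begin{equation}\label{P}
\begin{aligned}
P&=-\Delta+\xi_K+c_K-k^2-ik\chi,\\
P_\fr&=-\Delta+L+L^*+c_K-k^2-ik\chi .
\end{aligned}
\end{equation}

We shall apply Theorem \ref{tid} with the first of the two operators
\[
M=\big(-\Delta-k^2-ik(\gamma+\chi)\big)^{-1},\qquad M_0=(-\Delta-k^2-ik\gamma)^{-1}.
\]
Both have norm at most $(k\gamma)^{-1}$. The operator $M_0$ is convolution with the even function
\begin{equation}\label{m}
m(x)=\sum_{a\in2\pi\mathbb{Z}^3}\frac{e^{i\zeta|x+a|}}{4\pi|x+a|},\qquad \zeta=\sqrt{k^2+ik\gamma}=k+\frac{i\gamma}2+O(k^{-1}).
\end{equation}
We identify $\T$ with $[-\pi,\pi)^3$, on which $|m(x)|\le C/|x|$, and we write $m_y=m(\cdot-y)$.

\begin{lemma}\label{l1}
The operator $M-M_0$ has a continuous kernel, symmetric in $(x,y)$, whose supremum norm is $o(k)$.
\end{lemma}

\begin{proof}
We have $M-M_0=\sum_{n\ge1}(ikM_0\chi)^nM_0$. The $n$-th term has the kernel
\[
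ik\int_{\T}m_x\,\chi\,(ikM_0\chi)^{n-1}m_y ,
\]
which is continuous, symmetric and bounded by $Ck2^{-n}$. So it suffices to treat a fixed $n\ge1$. For bounded functions $b_1,\dots,b_n$ put
\[
I(b_n,\dots,b_1)(x,y)=k^n(M_0b_n\cdots M_0b_1m_y)(x).
\]

We first show that $I=O(1)$, uniformly in $x$ and $y$, when the $b_j$ are fixed trigonometric polynomials. By linearity we may take $b_j=e^{iq_j\cdot x}$. Let $p_0=0$ and $p_j=q_1+\dots+q_j$. Then $M_0b_n\cdots M_0b_1M_0$ is $e^{ip_n\cdot x}$ times the Fourier multiplier
\[
\prod_{j=0}^n\big(|p+p_j|^2-\zeta^2\big)^{-1}=\int\big(|p+p(t)|^2-z(t)\big)^{-n-1}dt .
\]
This is Feynman's formula, which applies because the numbers $|p+p_j|^2-\zeta^2$ all lie in the lower half-plane. Here $dt$ is the uniform probability on the simplex $\{t_j\ge0,\ \sum_{j=0}^n t_j=1\}$, and
\[
p(t)=\sum_jt_jp_j,\qquad z(t)=\zeta^2-\sum_jt_j|p_j-p(t)|^2 .
\]
The inverse Fourier transform on $\mathbb{R}^3$ of the integrand has modulus
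\[
\frac1{n!}\Big|\partial_z^n\frac{e^{i\sqrt z|x|}}{4\pi|x|}\Big|
=\frac1{n!}\Big|\partial_z^{n-1}\frac{e^{i\sqrt z|x|}}{8\pi\sqrt z}\Big|
\le Ck^{-n}(1+|x|)^{n-1}e^{-\gamma|x|/4},\qquad z=z(t).
\]
Periodization gives $I=O(1)$.

Next we write
\[
I(\chi,\dots,\chi)=I(b_n,\dots,b_1)+\sum_{j=1}^nI(\chi,\dots,\chi,\chi-b_j,b_{j-1},\dots,b_1).
\]
Put $f_0=m_y$ and $f_j=I(b_j,\dots,b_1)(\cdot,y)$. The $j$-th term of the sum is bounded by
\[
Ck\|(\chi-b_j)f_{j-1}\|\le Ck\|\chi-b_j\|_{L^8}\|f_{j-1}\|_{L^{8/3}} .
\]
By the first part of the proof and the bound $|m|\le C/|x|$, the last norm is bounded, uniformly in $k$ and $y$, by a constant that depends on $b_1,\dots,b_{j-1}$ but not on $b_j,\dots,b_n$. Given $\varepsilon>0$, we can therefore choose trigonometric polynomials $b_1,\dots,b_n$, one after the other, so that the sum is at most $\varepsilon k$. Hence $I(\chi,\dots,\chi)=o(k)$.
\end{proof}

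The next lemma is the only point in the proof of Theorem \ref{t2} where the hypothesis $|\omega|>0$ is used.

\begin{lemma}\label{l2}
There is $c_\sigma>0$, depending only on $\sigma$, such that $\delta=c_\sigma|\omega|$ lies in $(0,1)$ and, for large $k$,
\[
\|\eta(M^*M)\|\le1-\delta,\qquad\|\eta(MM^*)\|\le1-\delta .
\]
\end{lemma}

\begin{proof}
\emph{Step 1.} We claim that, for any measurable $U\subset\T$ and uniformly in $y$,
\begin{equation}\label{RL}
\int_U|m_y|^2dx=\int_U\beta(x-y)dx+o(1),\qquad \beta(x)=\sum_{a\in2\pi\mathbb{Z}^3}\frac{e^{-\gamma|x+a|}}{16\pi^2|x+a|^2}.
\end{equation}
Replacing $\zeta$ by $k+i\gamma/2$ in (\ref{m}) changes $m$ by $O(1/k)$. After this replacement, $|m|^2$ is a double series that converges absolutely in $L^1$, uniformly in $k$. Its diagonal terms add up to $\beta$. A term with $a\ne a'$ contributes
\[
\int_{[-\pi,\pi)^3}1_U(x+y)\,b_{aa'}(x)\,e^{ik(|x+a|-|x+a'|)}dx ,
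\]
where $b_{aa'}\in L^1$ does not depend on $k$. The phase is smooth, with nonzero gradient, outside a line. So the integral tends to zero by the coarea formula and the Riemann--Lebesgue lemma. The convergence is uniform in $y$, since the functions $1_U(\cdot+y)b_{aa'}$ form a compact subset of $L^1$. This proves (\ref{RL}). Note that
\begin{equation}\label{beta}
\int_{\T}\beta\,dx=\frac1{4\pi\gamma}=\frac1{\sigma^2},\qquad \beta\ge\beta_0:=\frac{e^{-\sqrt3\pi\gamma}}{48\pi^4}.
\end{equation}

\emph{Step 2.} The Ward identities $M-M^*=2ikM^*(\gamma+\chi)M$ and $M_0-M_0^*=2ik\gamma M_0^*M_0$ give
\[
M^*(\gamma+\chi)M=\gamma M_0^*M_0+\frac{(M-M_0)-(M-M_0)^*}{2ik}.
\]
All three terms have continuous kernels, so we may evaluate them on the diagonal. Write $M_y=M(\cdot,y)$. By Lemma \ref{l1}, (\ref{RL}) and (\ref{beta}),
\[
\|M_y\|^2+\tfrac12\|M_y\|_\omega^2=\sigma^{-2}+o(1),
\]
uniformly in $y$. On the other hand $m_y=M_y-ikM_0\chi M_y$, and so $\|m_y\|_\omega\le\frac32\|M_y\|_\omega$. Using (\ref{RL}) with $U=\omega$, we obtain, for large $k$,
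\[
\sigma^2\|M_y\|^2\le1-\tfrac29\sigma^2\beta_0|\omega|+o(1)\le1-\delta,\qquad\delta:=\tfrac15\sigma^2\beta_0|\omega|\le\tfrac15 .
\]

\emph{Step 3.} Each $B_j$ is $e_j$ multiplied by a number in $[0,\sigma]$. By Parseval's identity,
\[
(\eta(M^*M)f,f)\le\sigma^2\sum_j\|M(fe_j)\|^2=\sigma^2\iint|M(x,y)|^2|f(y)|^2dxdy\le(1-\delta)\|f\|^2 .
\]
The kernel of $M^*$ is $\overline{M(x,y)}$, so the same bound holds for $\eta(MM^*)$.
\end{proof}

\begin{theorem}\label{tfree}
Put $C_1=8/(\gamma\delta^2)$. For large $k$, the operator $P_\fr$ is invertible and $\|P_\fr^{-1}\|\le C_1/k$.
\end{theorem}

\begin{proof}
By Theorem \ref{tid} and Lemma \ref{l2}, the operator $\mathcal Q=M^{-1}+L+L^*+\eta(M)$ satisfies $\|\mathcal Q^{-1}\|\le C_1/(2k)$. Moreover,
\[
P_\fr=\mathcal Q-E,\qquad E=\eta(M)-c_K-ik\gamma .
\]
It suffices to prove that $\|E\mathcal Q^{-1}\|\to0$.

Let $\Gamma$ be the convolution kernel of $\Pi_K^2$. It is even, $\int\Gamma=1$, and $\int|\Gamma||x|^j\le CK^{-j}$ for $j=-1,0,1$. Since $\sum_jB_j(x)B_j(y)=\sigma^2\Gamma(x-y)$, the map $\eta$ multiplies kernels by $\sigma^2\Gamma(x-y)$. Schur's test and Lemma \ref{l1} give
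\[
\|\eta(M_0)\|\le CK,\qquad\|\eta(M-M_0)\|=o(k).
\]
Let $G$ be the Green function of $-\Delta$ with mean zero. Then $c_K=\sigma^2\int\Gamma G=O(K)$, and $\eta(M_0)-c_K-ik\gamma$ is the Fourier multiplier
\[
\sigma^2\int_{\T}\Gamma(x)\Big[m(x)\cos(p\cdot x)-G(x)-\frac{ik}{4\pi}\Big]dx .
\]
We have $m=e^{ik|x|}/(4\pi|x|)+O(1)$ and $G=1/(4\pi|x|)+O(1)$. Hence the bracket is $O(1+(k^2+|p|^2)|x|)$, and the multiplier is $O((k^2+|p|^2)/K)$. As $k^2/K=o(k)$, it follows that
\[
\|Eu\|\le o(k)\|u\|+CK^{-1}\|(\Delta+k^2)u\| .
\]
Finally, $\|L\|^2=\sigma^2\Gamma(0)\le CK^3$. Thus $\mathcal Q$ differs from $-\Delta-k^2$ by an operator of norm $O(K^{3/2})$, and $\|(\Delta+k^2)\mathcal Q^{-1}\|\le CK^{3/2}/k$. Therefore $\|E\mathcal Q^{-1}\|\le o(1)+CK^{1/2}/k\to0$.
\end{proof}

\section{Resolvent estimate for the truncated white noise}\label{s4}

In this section $k^2$ is an integer. We write $a_k\prec b_k$ if, almost surely, $\sup_k k^{-\varepsilon}a_k/b_k<\infty$ for every $\varepsilon>0$. Suppose that the $f_k$ are random trigonometric polynomials of degree $O(k^2)$ whose values lie in the Wiener chaoses of order at most two. Then
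\begin{equation}\label{chaos}
\|f_k\|_\infty\prec\sup_x\big(\E|f_k(x)|^2\big)^{1/2}.
\end{equation}
This follows from Bernstein's inequality $\|f_k\|_\infty\le Ck^{6/p}\|f_k\|_{L^p}$ with $p$ large, hypercontractivity, and the Borel--Cantelli lemma.

We need the following theorem from \cite[Section 2.1]{BBH}. We have replaced the parameter $\sigma_*$ of that paper by its upper bound $\mathsf v$.

\begin{proposition}\label{pBBH}
Let $A_0,\dots,A_n$ be self-adjoint $d\times d$ matrices, $d\ge2$. Put $Z=A_0+\sum_{j\ge1}g_jA_j$, $Z_\fr=A_0\otimes1+\sum_{j\ge1}A_j\otimes s_j$, and
\[
\mathsf s^2=\Big\|\sum_{j\ge1}A_j^2\Big\|,\qquad\mathsf v=\sup_{\sum|a_j|^2\le1}\Big\|\sum_{j\ge1}a_jA_j\Big\|_{\rm HS}.
\]
For every $\lambda\ge0$, with probability at least $1-e^{-\lambda^2}$,
\[
\spec Z\subset\spec Z_\fr+C\big\{(\mathsf s\mathsf v)^{1/2}(\log d)^{3/4}+\mathsf v\lambda\big\}[-1,1],
\]
where $C$ is a universal constant.
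\end{proposition}

We apply it after a second weighting. Put
\[
\mu=k^{11/10},\qquad\Lambda=\big((\Delta+k^2)^2+\mu^2\big)^{1/2},
\]
and let $\Lambda_p$, $p\in\mathbb{Z}^3$, be the symbol of $\Lambda$.

\begin{lemma}\label{l3}
We have
\begin{align}
\sum_{|q|\le2K}\Lambda_{p+q}^{-1}&\le CK&&\text{for all }p,\label{la}\\
\sum_{p:\ |p|,|p+q|\le k^3}\Lambda_p^{-1}\Lambda_{p+q}^{-1}&\le Ck^{-1/2}\log^2k&&\text{for }|q|\ge k^{1/2}.\label{lb}
\end{align}
\end{lemma}

\begin{proof}
Let $R\ge\mu$. If $\Lambda_p\le R$, the unit cube centered at $p$ lies in the shell $\{x:\,||x|^2-k^2|\le CR\}$. Every plane section of this shell has area at most $CR$. Hence $\#\{p:\Lambda_p\le R\}\le CR(k+\sqrt R)$. By dyadic summation, the terms of (\ref{la}) with $\Lambda_{p+q}\le K^2$ contribute at most $C(k\log k+K)\le CK$. The other terms contribute at most $CK^3K^{-2}$.

If also $\Lambda_{p+q}\le R'$, where $R'\ge R$, then $|2p\cdot q+|q|^2|\le2R'$. The cube then lies in a fixed slab of width $2R'/|q|+2\le CR'k^{-1/2}$. So there are at most $CRR'k^{-1/2}$ such points $p$. The case $R'\le R$ is symmetric. Summing over $O(\log^2k)$ dyadic pairs $(R,R')$ gives (\ref{lb}).
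\end{proof}

\begin{theorem}\label{tG}
Almost surely, $P$ is invertible and $\|P^{-1}\|\le2C_1/k$ for all sufficiently large $k$ with $k^2\in\mathbb{N}$.
\end{theorem}

\begin{proof}
Let $J=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ and consider the self-adjoint operator
\[
\mathbf P=\begin{pmatrix}0&P\\P^*&0\end{pmatrix}=\mathbf D+\mathbf V+\xi_KJ,\qquad\mathbf D=(-\Delta-k^2)J .
\]
Here $\mathbf V$ is deterministic and $\|\mathbf V\|\le CK$. For $0\le t\le k/(2C_1)$, introduce the bounded self-adjoint operator
\[
Z(t)=\Lambda^{-1/2}(\mathbf P-t)\Lambda^{-1/2}.
\]
Define $\mathbf P_\fr$ and $Z_\fr(t)$ in the same way from $P_\fr$. The spectrum of $\mathbf P$ is discrete and symmetric about $0$. So it suffices to show that $Z(t)$ is injective for all these $t$.

\emph{Step 1. A gap for the free model.} The operator $\eta(\Lambda^{-1})$ is the Fourier multiplier $\sigma^2(2\pi)^{-3}\sum_q\phi(q/K)^2\Lambda_{p+q}^{-1}$. By (\ref{la}),
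\begin{equation}\label{small}
\|\Lambda^{-1/2}L\Lambda^{-1/2}\|^2=\Big\|\sum_j(\Lambda^{-1/2}B_j\Lambda^{-1/2})^2\Big\|\le CK/\mu\to0 .
\end{equation}
Put $S=(\mathbf P_\fr-t)^{-1}$ and $R=(\mathbf P_\fr-t-i\mu)^{-1}$. Theorem \ref{tfree} shows that $S$ exists and $\|S\|\le2C_1/k$. The operator $\Lambda^{-1/2}(\mathbf D-i\mu)\Lambda^{-1/2}$ is unitary, and it differs from $Z_\fr(t)-i\mu\Lambda^{-1}$ by $o(1)$. Hence $\|\Lambda^{1/2}R\Lambda^{1/2}\|\le2$, and both $\|\Lambda^{1/2}R\|$ and $\|R\Lambda^{1/2}\|$ are at most $2\mu^{-1/2}$. The resolvent identity $S=R-i\mu R^2-\mu^2RSR$ now gives $\|\Lambda^{1/2}S\Lambda^{1/2}\|\le6+8C_1\mu/k$. In other words,
\begin{equation}\label{gap}
\operatorname{dist}\big(0,\spec Z_\fr(t)\big)\ge ck^{-1/10}.
\end{equation}

\emph{Step 2. Reduction to a matrix.} Let $\mathcal J$ be the set of indices $j$ for which the frequency of $e_j$ has length between $k^{1/2}$ and $2K$. Let $Q$ be the orthogonal projection onto the frequencies $|p|\le k^3$. Put
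\[
Z'(t)=\mathbf D\Lambda^{-1}+Q\Lambda^{-1/2}(\mathbf V-t)\Lambda^{-1/2}Q+\sum_{j\in\mathcal J}g_jA_j,\qquad A_j=Q\Lambda^{-1/2}B_jJ\Lambda^{-1/2}Q,
\]
and define $Z'_\fr(t)$ by replacing $g_j$ with $s_j$. By (\ref{chaos}), almost surely for large $k$,
\[
\Big\|\sum_{j\notin\mathcal J}g_jB_j\Big\|_\infty\le k^{4/5},\qquad\|\xi_K\|_\infty\le k^2 .
\]
The free counterparts obey the same bounds, because $\|\sum B_j\otimes s_j\|\le2\|\sum B_j^2\|^{1/2}$ for any set of indices. Since $\Lambda\ge\mu$ and $\|(1-Q)\Lambda^{-1/2}\|\le2k^{-3}$, we get
\begin{equation}\label{trunc}
\|Z(t)-Z'(t)\|+\|Z_\fr(t)-Z'_\fr(t)\|\le Ck^{-3/10}.
\end{equation}
Both $Z'(t)$ and $Z'_\fr(t)$ commute with $Q$. On the range of $1-Q$ they equal $\mathbf D\Lambda^{-1}$, whose modulus is at least $1/2$ there. On the range of $Q$, the operator $Z'(t)$ is a Gaussian matrix of size $d\le Ck^9$.

\emph{Step 3. Comparison.} For this matrix, (\ref{small}) gives $\mathsf s\le1$. If $\sum|a_j|^2\le1$, the function $\sum_{j\in\mathcal J}a_jB_j=\sum_qb_qe^{iq\cdot x}$ satisfies $\sum|b_q|^2\le C$, and $b_q=0$ for $|q|<k^{1/2}$. By (\ref{lb}),
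\[
\Big\|\sum_{j\in\mathcal J}a_jA_j\Big\|_{\rm HS}^2=2\sum_q|b_q|^2\sum_{p:\ |p|,|p+q|\le k^3}\Lambda_p^{-1}\Lambda_{p+q}^{-1}\le Ck^{-1/2}\log^2k .
\]
So $\mathsf v\le Ck^{-1/4}\log k$. We apply Proposition \ref{pBBH} with $\lambda=k^{1/10}$. The resulting error is $O(k^{-1/8}\log^2k)=o(k^{-1/10})$. By (\ref{gap}) and the free part of (\ref{trunc}), we have $\operatorname{dist}(0,\spec Z'(t))\ge\frac c2k^{-1/10}$ outside an event of probability at most $\exp(-k^{1/5})$.

These probabilities are summable over $k^2\in\mathbb{N}$ and the integers $t\in[0,k/(2C_1)]$. Moreover $\|Z(t)-Z(t')\|\le|t-t'|/\mu$. By the Borel--Cantelli lemma and (\ref{trunc}), almost surely for large $k$, the operator $Z(t)$ is invertible for all real $t\in[0,k/(2C_1)]$.
\end{proof}

\section{A Carleman estimate with singular weight}\label{s5}

By (\ref{XY}), $\E|X(x)-X(y)|^2\le C|x-y|$. Dudley's entropy bound and Proposition \ref{p1} show that, almost surely,
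\begin{equation}\label{levy}
|W(x)-W(y)|\le C\varpi(|x-y|)\quad\text{for }|x-y|\le e^{-1},\qquad\varpi(h)=\sqrt{h\log(1/h)} .
\end{equation}
From now on, constants may depend on the realization and on $V_0,V_1$. This section proves the following auxiliary fact.

\begin{proposition}\label{pUC}
If (\ref{levy}) holds, no eigenfunction of $H$ vanishes on a set of positive measure.
\end{proposition}

Unique continuation for scalar conductivities is due to Jeznach \cite{Je} for H\"older exponents above $2/3$, and to M.~Liu \cite{Li} for the exponent $1/2$. The logarithm in (\ref{levy}) places $\rho$ just outside these results, so we include a proof. Like \cite{Z}, it rests on a pointwise weighted identity, used with a singular weight. Convexified logarithmic weights and sources in divergence form are standard in elliptic Carleman estimates; see \cite{KT,IP}.

Write $r=|x|=e^{-t}$ with $t\ge2$. For a large parameter $\tau$, set
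\[
\nu(t)=\tau^{1-e^{-t/2}},\qquad\ell(t)=\int_2^t\nu,\qquad\theta=e^\ell,\qquad h=\frac r\nu,\qquad\Theta=\frac{\nu'}{\nu^2}=\frac{r^{1/2}\log\tau}{2\nu}.
\]
Then
\begin{equation}\label{nu}
\tau^{1/2}\le\nu\le\tau,\qquad0<\nu'\le\nu\log\tau,\qquad|\nu''|\le\nu'\log\tau,\qquad\Theta\le1 .
\end{equation}

\begin{lemma}\label{lC}
There are absolute constants $C$ and $\tau_0$ with the following property. Let $z\in H^1$ and $f,F\in L^2$ be real and compactly supported in $\{0<|x|<e^{-2}\}$, with $\Delta z=f+\dv F$. Then
\begin{equation}\label{carl}
\int\Theta\theta^2\big(|\nabla z|^2+h^{-2}z^2\big)dx\le C\int\theta^2\big(|F|^2+h^2f^2\big)dx,\qquad\forall\,\tau\ge\tau_0 .
\end{equation}
\end{lemma}

\begin{proof}
Let $A=(\frac14-\Delta_{S^2})^{1/2}$. On the cylinder $\mathbb{R}\times S^2$, the function $\tilde z=r^{1/2}z$ satisfies
\[
\tilde z_{tt}-A^2\tilde z=r^{5/2}f+\partial_tF_0+AF_1,
\]
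where, for each $t$, the norms of $F_0$ and $F_1$ in $L^2(S^2)$ are bounded by a constant times that of $r^{3/2}F$. Expand in spherical harmonics. Since $dx$ is $r^3$ times the measure of the cylinder, it suffices to prove that
\begin{equation}\label{ode}
\int\Theta\theta^2\big[y'^2+(a^2+\nu^2)y^2\big]dt\le C\int\theta^2\big(\nu^{-2}g^2+F_0^2+F_1^2\big)dt
\end{equation}
whenever $a\ge1/2$ and $y''-a^2y=g+F_0'+aF_1$, all functions being scalar and compactly supported in $(2,\infty)$.

For a smooth function $\psi$, a real constant $s$ and $w=e^\psi u$, we have the pointwise identity
\begin{equation}\label{pw}
e^{2\psi}(u'-su)^2+\big[(\psi'+s)w^2\big]'=w'^2+\big[(\psi'+s)^2+\psi''\big]w^2 .
\end{equation}
The functions $y_\pm=y'-F_0\pm ay$ belong to $H^1$ and satisfy $y_\pm'\mp ay_\pm=g+aF_1\pm aF_0$. We integrate (\ref{pw}) with $u=y_\pm$, $s=\pm a$ and $\psi=\ell-\log(\nu+a)$. For large $\tau$, (\ref{nu}) gives $0\le\psi'\le\nu$ and $\psi''\ge\nu'/2$. Considering separately $a\le2\nu$ and $a\ge2\nu$, we find
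\[
\frac{(\psi'\pm a)^2+\psi''}{(\nu+a)^2}\ge\frac\Theta{18}.
\]
Hence $\int\Theta\theta^2y_\pm^2\,dt$ is bounded by the right side of (\ref{ode}). Since $2ay=y_+-y_-$ and $2y'=y_++y_-+2F_0$, this controls the terms $y'^2$ and $a^2y^2$.

For the last term, we integrate (\ref{pw}) with $u=y$, $s=0$ and $\psi=\ell+\frac12\log\Theta$. The first two derivatives of $\log\Theta$ are $O(\log\tau)$, so $\psi'^2+\psi''\ge\nu^2/2$. Thus $\int\Theta\theta^2\nu^2y^2dt\le2\int\Theta\theta^2y'^2dt$, and (\ref{ode}) follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pUC}]
Let $H(e^Wv)=\lambda e^Wv$, where $v$ vanishes on a set $U$ of positive measure. We may assume that $v$ is real. By (\ref{form}),
\begin{equation}\label{eig}
\dv(\rho\nabla v+V_1v)=V_1\cdot\nabla v+(V_0-\lambda\rho)v .
\end{equation}

\emph{Step 1.} We argue as in \cite{FG}, with the origin at a density point of $U$. The inequalities of H\"older, Sobolev and Caccioppoli give, as $r\to0$,
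\[
\int_{|x|<r}v^2dx\le C\frac{|\{|x|<r\}\setminus U|^{2/3}}{r^2}\int_{|x|<2r}v^2dx=o(1)\int_{|x|<2r}v^2dx .
\]
Iterating, and using Caccioppoli's inequality again, we get $\int_{|x|<r}(v^2+|\nabla v|^2)dx=O(r^n)$ for every $n$.

\emph{Step 2.} Let $\vartheta\in C_c^\infty(\{0<|x|<r_0\})$, where $r_0<e^{-2}$. Put $\tilde v=\vartheta v$ and $R=|\nabla\vartheta|(|v|+|\nabla v|)$. By (\ref{eig}),
\[
\dv(\rho\nabla\tilde v)=g+\dv G,\qquad|G|\le C(|\tilde v|+R),\qquad|g|\le C(|\tilde v|+|\nabla\tilde v|+R).
\]
We smooth $W$ at the scale $h$. With a standard mollifier $j$ supported in the unit ball, set
\[
\widetilde W(x)=\int W(x')\,h(x)^{-3}j\Big(\frac{x-x'}{h(x)}\Big)dx' .
\]
For large $\tau$ we have $|\nabla h|\le1$ and $h|\nabla^2h|\le1$. As the kernel has integral one for each $x$, (\ref{levy}) yields
\[
|W-\widetilde W|+h|\nabla\widetilde W|+h^2|\nabla^2\widetilde W|\le C\varpi(h).
\]
Put $\alpha=e^{\widetilde W}$ and $z=\alpha\tilde v$. From $\Delta z=\alpha^{-1}\dv(\alpha^2\nabla\tilde v)+\tilde v\Delta\alpha$ we get $\Delta z=f+\dv F$, where
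\[
F=\alpha^{-1}\big[G+(\alpha^2-\rho)\nabla\tilde v\big],\qquad f=\alpha^{-1}g+\nabla\widetilde W\cdot F+\tilde v\Delta\alpha .
\]
Since $h\le\varpi(h)\le1$, it follows that
\[
|F|+h|f|\le C\varpi(h)\big(|\nabla z|+h^{-1}|z|\big)+CR .
\]
Now $\varpi(h)^2\le\frac r\nu(\log\tau+t)\le2r^{1/2}(1+|\log r|)\,\Theta$. So if $r_0$ is small, independently of $\tau$ and of the position of the origin, the terms containing $z$ are absorbed by the left side of (\ref{carl}). Since $\Theta h^{-2}\ge1$, we arrive at
\begin{equation}\label{abs}
\int\theta^2\vartheta^2v^2dx\le C\int\theta^2|\nabla\vartheta|^2(v^2+|\nabla v|^2)dx,
\end{equation}
with $C$ independent of $\tau$ and $\vartheta$.

\emph{Step 3.} Take $\vartheta=1$ on $\{\varepsilon\le r\le r_0/2\}$, with $|\nabla\vartheta|\le C/\varepsilon$ for $r\le\varepsilon$, and with $\vartheta$ independent of $\varepsilon$ for $r\ge r_0/2$. Since $\theta\le r^{-\tau}$, Step 1 shows that the region $r\le\varepsilon$ contributes nothing to (\ref{abs}) in the limit $\varepsilon\to0$. By (\ref{nu}), the values of $\theta$ on $\{r\le r_0/4\}$ exceed those on $\{r_0/2\le r\le r_0\}$ by a factor of at least $2^{\sqrt\tau}$. Letting $\tau\to\infty$, we find $v=0$ on $\{r<r_0/4\}$. A chain of balls gives $v=0$ on $\T$.
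\end{proof}

\section{Proof of Theorems \ref{t1}--\ref{t2}}\label{s6}

\begin{proof}[Proof of Theorem \ref{t2}]
We have to remove the cut-off from Theorem \ref{tG}. We shall prove that, almost surely, for all large $k$ with $k^2\in\mathbb{N}$,
\begin{equation}\label{goal}
\|(H-k^2-ik\chi)u\|\ge\frac k{4C_1}\|u\|,\qquad\forall\,u\in D(H).
\end{equation}
Changing $k^2$ by at most $1$ changes the left side by at most $C\|u\|$. So (\ref{goal}) extends to all large real $k$, with $8C_1$ in place of $4C_1$. This gives (\ref{hautus}), because $\chi=\frac\gamma21_\omega$ and $C_1=8\gamma^{-1}c_\sigma^{-2}|\omega|^{-2}$.

\emph{Step 1. The coefficients.} Let $X_K,Y_K,W_K$ be the images of $X,Y,W$ under $\Pi_K$, and put
\[
\kappa=k\log k,\qquad\rho_K=e^{2W_K},\qquad q_K=\xi_K+c_K-\Delta W_K-|\nabla W_K|^2 .
\]
The functions $\rho_K$ are uniformly positive, and bounded in $C^{1/2-\varepsilon}$ for each $\varepsilon>0$. We claim that
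\begin{align}
\|\rho-\rho_K\|_\infty&\prec K^{-1/2},&\|\Pi_{4\kappa}(\rho-\rho_K)\|_\infty&\prec K^{-1},\label{e1}\\
\|\rho_Kq_K\|_\infty&\prec K,&\|\Pi_{4\kappa}(\rho_Kq_K)\|_\infty&\prec k^{39/40}.\label{e2}
\end{align}

We have $\|W-W_K\|_\infty\prec K^{-1/2}$ and $\|\rho_K-\Pi_{K/8}\rho_K\|_\infty\prec K^{-1/2}$. Hence $\rho-\rho_K$ equals $2(\Pi_{K/8}\rho_K)(W-W_K)$ up to a uniform error $\prec K^{-1}$. This product has no frequencies of length below $3K/4$, which proves (\ref{e1}).

Next put $N_K=|\nabla X_K|^2-c_K$. By (\ref{XY}),
\[
q_K=(\Pi_KN-N_K)+\big(\langle\xi\rangle-\langle N\rangle-2\nabla X_K\cdot\nabla Y_K-|\nabla Y_K|^2\big).
\]
By Proposition \ref{p1}, the first bracket is $\prec K$ and the second is $\prec K^{1/2}$ in the supremum norm. For large $k$ we have $\Pi_{10\kappa}\Pi_K=\Pi_{10\kappa}$, and Wick's formula gives
\[
\E|\Pi_{10\kappa}(N-N_K)(x)|^2\le C\sum_{\substack{p,p'\ne0\\|p+p'|\le20\kappa}}\frac{\big(1-\phi(p/K)\phi(p'/K)\big)^2}{|p|^2|p'|^2}\le C\frac{\kappa^3}K .
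\]
Indeed, in the nonzero terms $|p|$ and $|p'|$ are comparable and at least $K/2$. So (\ref{chaos}) gives $\|\Pi_{10\kappa}q_K\|_\infty\prec k^{3/2}K^{-1/2}=k^{39/40}$. Finally,
\[
\Pi_{4\kappa}(\rho_Kq_K)=\Pi_{4\kappa}\big[(\Pi_\kappa\rho_K)\Pi_{10\kappa}q_K\big]+\Pi_{4\kappa}\big[(\rho_K-\Pi_\kappa\rho_K)q_K\big],
\]
and the last term is $\prec k^{-1/2}K$. This proves (\ref{e2}).

\emph{Step 2. Two equations.} Suppose that (\ref{goal}) fails for some large $k$. Then there is $u\in D(H)$ with $\|u\|=1$ such that $f=(H-k^2-ik\chi)u$ satisfies $\|f\|\le k/(4C_1)$. All the bounds below are uniform in such $u$. Put
\[
v=e^{-W}u,\qquad\tilde u=e^{W_K}v,\qquad w=k\,e^{-W_K}(P^*)^{-1}\tilde u .
\]
By Theorem \ref{tG},
\begin{equation}\label{norms}
\|\tilde u\|=1+o(1),\qquad\|e^Ww\|\le2C_1+o(1).
\end{equation}
For all $\varphi\in H^1(\T)$, (\ref{form}) and (\ref{P}) give
\begin{align}
\int\rho\big[\nabla v\cdot\nabla\bar\varphi-(k^2+ik\chi)v\bar\varphi\big]+\int\big[V_1\cdot\nabla(v\bar\varphi)+V_0v\bar\varphi\big]&=(f,e^W\varphi),\label{w1}\\
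\int\rho_K\big[\nabla\varphi\cdot\nabla\bar w-(k^2+ik\chi)\varphi\bar w\big]+\int\rho_Kq_K\varphi\bar w&=k(e^{W_K}\varphi,\tilde u).\label{w2}
\end{align}
Write $\|\varphi\|_{1,k}=\|\nabla\varphi\|+k\|\varphi\|$. Taking $\varphi=v$ in (\ref{w1}) and $\varphi=w$ in (\ref{w2}), we get
\begin{equation}\label{H1}
\|v\|_{1,k}+\|w\|_{1,k}\le Ck .
\end{equation}

\emph{Step 3. High frequencies of $v$ and $w$.} Let $(z,\tilde\rho)$ be either $(v,\rho)$ or $(w,\rho_K)$. By (\ref{e2}) and (\ref{w1})--(\ref{H1}),
\[
\Big|\int\tilde\rho\big(\nabla z\cdot\nabla\bar\varphi-k^2z\bar\varphi\big)\Big|\le Ck^{1/4}\|\varphi\|_{1,k}.
\]
Let $S=1-\Pi_\kappa$ and take $\varphi=S^2z$. The integral becomes
\[
\int\tilde\rho\big(|\nabla Sz|^2-k^2|Sz|^2\big)+([S,\tilde\rho]\nabla z,\nabla Sz)-k^2([S,\tilde\rho]z,Sz).
\]
Since $k\|Sz\|\le\|\nabla Sz\|/\log k$, the first term is at least $c\|Sz\|_{1,k}^2$ for large $k$. Schur's test and the H\"older bound on $\tilde\rho$ give $\|[S,\tilde\rho]\|\prec k^{-1/2}$. Together with (\ref{H1}), this yields
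\begin{equation}\label{high}
\|Sv\|_{1,k}+\|Sw\|_{1,k}\prec k^{1/2}.
\end{equation}
Split $v=\Pi_\kappa v+Sv$ and $w=\Pi_\kappa w+Sw$. A product of the two low frequency parts has frequencies of length at most $4\kappa$. Hence, uniformly in $F\in L^\infty(\T)$,
\begin{equation}\label{bil}
k^{-2}\Big|\int F\nabla v\cdot\nabla\bar w\Big|+\Big|\int Fv\bar w\Big|\prec\|\Pi_{4\kappa}F\|_\infty+k^{-1/2}\|F\|_\infty .
\end{equation}

\emph{Step 4. Conclusion.} We subtract (\ref{w2}) with $\varphi=v$ from (\ref{w1}) with $\varphi=w$:
\begin{align*}
(f,e^Ww)-k\|\tilde u\|^2={}&\int(\rho-\rho_K)\big(\nabla v\cdot\nabla\bar w-k^2v\bar w\big)-\int\rho_Kq_Kv\bar w\\
&+\int\big[V_0-ik\chi(\rho-\rho_K)\big]v\bar w+\int V_1\cdot\nabla(v\bar w).
\end{align*}
By (\ref{e1}), (\ref{e2}) and (\ref{bil}), the first two integrals are $\prec k^{39/40}$ in modulus. The third is $o(k)$. In the fourth, write $V_1$ as a smooth field plus a field of supremum norm at most $\varepsilon$, and integrate the smooth part by parts. By (\ref{H1}) the result is at most $C_\varepsilon+C\varepsilon k$ in modulus, so this integral is also $o(k)$. In view of (\ref{norms}),
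\[
k\le|(f,e^Ww)|+o(k)\le\frac k2+o(k).
\]
This is impossible for large $k$, and (\ref{goal}) is proved.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
We combine the Fourier transform argument of \cite{BZ,Mi1} with the compactness--uniqueness argument of \cite{BLR}.

\emph{Step 1.} Fix a nonzero real $\psi_1\in C_c^\infty(0,1)$ and put $\psi(t)=\psi_1(t/T_1)$. Here $T_1$ is a multiple of $C_0$, with a factor depending only on $\psi_1$, so large that
\begin{equation}\label{T1}
C_0\big(2\|\psi'\|_{L^2}+\|\psi''\|_{L^2}\big)\le\tfrac14\|\psi\|_{L^2}.
\end{equation}
Let $k_1\ge2k_0$, and let $\mathcal E\subset L^2(\T)\times\cH^{-1}$ be the space of data with spectral support in $\{H\ge k_1^2\}$. It is closed and has finite codimension. Take data in $\mathcal E$ that are finite sums of eigenfunctions, and put $e^2=\|y_0\|^2+\|H^{-1/2}y_1\|^2$. Then $\|y(t)\|\le e$. Expanding in eigenfunctions and applying the Riemann--Lebesgue lemma to $\psi^2$, we also have
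\[
\|\psi y\|_{L^2(\mathbb{R}\times\T)}\ge\tfrac12\|\psi\|_{L^2}\,e,
\]
provided $k_1$ is large enough. The Fourier transform in time satisfies
\[
(H-k^2)\widehat{\psi y}(k)=2ik\,\widehat{\psi'y}(k)-\widehat{\psi''y}(k).
\]
We use (\ref{hautus}) for $|k|\ge k_0$, and the inequality $H-k^2\ge3k_0^2$ on our spectral subspace for $|k|<k_0$. In both cases,
\[
\|\widehat{\psi y}(k)\|\le C_0\big(2\|\widehat{\psi'y}(k)\|+\|\widehat{\psi''y}(k)\|+\|\widehat{\psi y}(k)\|_\omega\big).
\]
Plancherel's theorem and (\ref{T1}) give $e\le C\|y\|_{L^2((0,T_1)\times\omega)}$. By density, (\ref{obs}) holds on $\mathcal E$ for every $T\ge T_1$.

\emph{Step 2.} For $T\ge T_1$, let $\mathcal N_T$ be the space of data whose solution vanishes on $(0,T)\times\omega$. By Step 1 it has finite dimension, and it does not increase with $T$. So it equals a fixed space $\mathcal N$ for all $T$ in some interval $[T',T'']\subset(T_1,2T_1)$ with $T'<T''$. The wave flow at times $s\in[0,T''-T']$ maps $\mathcal N_{T''}$ into $\mathcal N_{T'}$. Hence $\mathcal N$ is invariant under the flow.

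If $\mathcal N\ne\{0\}$, it contains an eigenvector of the generator. The corresponding solution is $e^{zt}u$, where $u\neq0$, $Hu=-z^2u$ and $u=0$ on $\omega$. This contradicts Proposition \ref{pUC}. So for $T\ge2T_1$ the bounded map $(y_0,y_1)\mapsto y|_{(0,T)\times\omega}$ is injective. Its range is closed, since it is bounded below on $\mathcal E$. The open mapping theorem gives (\ref{obs}), and $2T_1$ has the form $C_\sigma|\omega|^{-2}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c1}]
Assertion (i) is the dual form of (\ref{obs}).

For (ii) we use the transmutation theorems of Miller \cite{Mi1,Mi2}. Let $A\ge1$ be self-adjoint on a Hilbert space $\mathfrak h$, let $B$ be bounded, and suppose that $y''+Ay=Bg$ is exactly controllable in $D(A^{1/2})\times\mathfrak h$ in some time. These theorems state that $iy'-Ay=Bg$ is then exactly controllable, and $y'+Ay=Bg$ null controllable, in $\mathfrak h$ in every positive time. We take $A=H+c$ with $c$ large. This amounts to replacing $V_0$ by $V_0+c\rho$, so (i) applies to $A$. The constant $c$ is removed by multiplying the state and the control by $e^{ict}$ or $e^{ct}$.

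Finally, (iii) follows from (\ref{hautus}) for the eigenvalues in $[k_0^2,\infty)$. The other eigenspaces are finite in number and finite-dimensional, and for them it follows from Proposition \ref{pUC}.
\end{proof}

\end{document}
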